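\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BD}{\mathbb D}
\newcommand{\BF}{\mathbb F}
\newcommand{\BL}{\mathbb L}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CU}{\mathcal U}
\newcommand{\CX}{\mathcal X}
\newcommand{\bV}{\mathbf V}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
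\newcommand{\ov}{\overline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Congruence kernels and Dehn fillings]{Congruence kernels and Dehn fillings of quaternionic hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a cocompact congruence lattice in $\Sp(n,1)$, with $n\geq 5$. We show that finitely many real hyperbolic sublattices of $\Gamma$ detect all its non-congruence finite quotients. It follows that the deep congruence Dehn fillings along these sublattices are infinite hyperbolic groups with finite profinite completion. The proof uses the reduction of unitary Shimura varieties at ramified primes.
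\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fricke and Klein already knew that $\SL_2(\BZ)$ has subgroups of finite index which are not congruence subgroups. For a general arithmetic lattice, the gap between the two kinds of subgroups is measured by the congruence kernel, and Serre \cite{Se} conjectured that this group is finite in higher rank and infinite in rank one; see \cite{PR2} for a survey. In rank one, the conjecture holds for the arithmetic lattices of simplest type in $\SO(n,1)$ and $\SU(n,1)$, because these have subgroups of finite index with infinite abelianization \cite{Mi, Ka}. For $\Sp(n,1)$ with $n\geq 2$, property (T) excludes such subgroups, and very little is known about the finite quotients of a lattice.

A cocompact lattice in $\Sp(n,1)$ is also a hyperbolic group. As such it has many infinite hyperbolic quotients, for instance its Dehn fillings along totally geodesic submanifolds \cite{Os, GM}. If the congruence kernel were finite, these quotients would have only finitely many finite quotients, cf.\ Lubotzky \cite{Lu}. Can one determine the finite quotients of such a filling without knowing the congruence kernel? We show that one can, for a suitable submanifold of dimension four.

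Let $k\neq\BQ$ be a totally real number field, and let $D$ be a totally definite quaternion algebra over $k$. Let $(V,h)$ be a hermitian $D$-space of dimension $m=n+1$ which has signature $(n,1)$ at one real place $\tau_0$ and is positive definite at the others. Put $G=\U(V)$. For a compact open subgroup $K\subset G(\BA_f)$, the group
\[
\Gamma=G(k)\cap K
\]
is a cocompact lattice in $\Sp(n,1)$. For $n\geq2$, every cocompact lattice is commensurable with a conjugate of one of these \cite{Co, GS}.

A $D$-subspace $\Pi\subset V$ of dimension two is called \emph{indefinite} if it has signature $(1,1)$ at $\tau_0$. Then $\Gamma_\Pi=\Gamma\cap\U(\Pi)$ is a cocompact lattice in $\Sp(1,1)\simeq\mathrm{Spin}(4,1)$, and it acts on a totally geodesic real hyperbolic $4$-space. We say that a homomorphism from an arithmetic group to a finite group is \emph{congruence} if its kernel contains a congruence subgroup. Here is our first result.

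\begin{theorem}\label{main1}
Let $n\geq5$. There are finitely many indefinite subspaces $\Pi_1,\dots,\Pi_r$ of dimension two, depending only on $\Gamma$, with the following property. A homomorphism from $\Gamma$ to a finite group is congruence if and only if its restrictions to $\Gamma_{\Pi_1},\dots,\Gamma_{\Pi_r}$ are congruence.
\end{theorem}

Equivalently, the congruence kernel of $\Gamma$ is generated, as a closed normal subgroup of $\wh\Gamma$, by the images of the congruence kernels of the $\Gamma_{\Pi_i}$. The subspaces $\Pi_i$ are explicit, and $r$ is a class number of a definite group, cf.\ \S\ref{ss:planes}.

Since one finite list serves for all finite quotients, we can fill along it. We call $K$ \emph{small} if it stabilizes a lattice $\BL\subset V$ over a maximal order of $D$ and acts trivially on $\BL/3\BL$.

\begin{theorem}\label{main2}
Let $n\geq 5$, let $K$ be small, and let $\Pi_1,\dots,\Pi_r$ be as in Theorem \ref{main1} and pairwise inequivalent under $\Gamma$. For normal congruence subgroups $\Delta_i\subset\Gamma_{\Pi_i}$, put
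\[
\ov\Gamma=\Gamma/\langle\!\langle\Delta_1,\dots,\Delta_r\rangle\!\rangle ,
\]
and let $J$ be the closed normal subgroup of $K$ generated by the $\Delta_i$.

{\rm (i)} The profinite completion of $\ov\Gamma$ is $K/J$, and this group is finite.

{\rm (ii)} If the $\Delta_i$ avoid a certain finite subset of $\Gamma\smallsetminus\{1\}$, then $\ov\Gamma$ is an infinite hyperbolic group.

In particular, no sufficiently deep congruence Dehn filling of $\Gamma$ along the $\Gamma_{\Pi_i}$ is residually finite.
\end{theorem}

Part (ii) is standard; the content is in part (i). The existence of hyperbolic groups which are not residually finite is not new. It was established recently in \cite{OAI}, and non-sofic examples followed in \cite{ST, LM}. We do not use these papers. What Theorem \ref{main2} adds is that the phenomenon occurs for all deep congruence fillings of a locally symmetric manifold along a fixed submanifold, and that the profinite completion can be computed.

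Some limitations should be pointed out. We do not decide whether the congruence kernel of $\Gamma$ is finite, and we say nothing about fillings by non-congruence subgroups. The bound $n\geq5$ provides room for the linear algebra in Lemmas \ref{chain} and \ref{bridge}, and we do not claim that it is optimal. The hypothesis $k\neq\BQ$ makes our Shimura varieties proper.

The manifold attached to $\Gamma$ is not an algebraic variety. However, it contains unitary Shimura varieties for every CM extension $F$ of $k$ inside $D$. Given a finite cover, we choose a large prime $p$, and then a field $F$ which is \emph{ramified} above $p$. The integral models of the Shimura varieties for $F$ are smooth outside finitely many points, and the cover extends to them if its monodromy at these points vanishes. We show that this vanishing depends only on an invariant of the point which lies in a finite set independent of $p$ and $F$. It can therefore be tested on Shimura curves inside the finitely many $\Pi_i$. A cover which extends is controlled by its restriction to the basic locus, and this is uniformized by a $p$-arithmetic group of rank two, for which the congruence subgroup problem is solved.

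The idea that the supersingular locus governs congruence covers goes back to Ihara \cite{Ih}. Our geometric input is the local model of Pappas \cite{Pa} and the description of the basic locus by Rapoport, Terstiege and Wilson \cite{RTW}. The Hasse invariants in \S\ref{ss:hasse} are modeled on those for K3 surfaces \cite{GK}, and their use for connectedness follows Oort \cite{Oo}. The passage from the unitary subgroups to $G$ is in the spirit of Kneser's geometric method \cite{Kn}.

The paper is arranged as follows. Section \ref{s:kernel} recalls what we need on congruence kernels and defines the $\Pi_i$. Section \ref{s:shimura} introduces the Shimura varieties. Their singular points are studied in Section \ref{s:local} and their basic locus in Section \ref{s:basic}. In Section \ref{s:good} we show that the cover has good reduction. The two theorems are proved in Sections \ref{s:proof1} and \ref{s:proof2}.

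\smallskip
\noindent{\bf Notation:} We write $\BA_f$ for the finite adeles of $k$. An upper index $p$ or $w$ indicates that the places above $p$, resp.\ the place $w$, are omitted; for instance, $V^p=V\otimes_k\BA_f^p$. Modules are right modules, and $h(xa,yb)=\bar a\,h(x,y)\,b$. The unitary group of a non-degenerate subspace acts trivially on the orthogonal complement. We use strong approximation \cite[Thm.~7.12]{PlR} freely.

\section{Congruence kernels}\label{s:kernel}

\subsection{Results in higher rank}
Let $\wh G$ be the completion of $G(k)$ with respect to the subgroups of finite index of $\Gamma$. It contains $\wh\Gamma$ as an open subgroup, and the congruence kernel $C$ is defined by the exact sequence
\[
1\to C\to\wh G\to G(\BA_f)\to1 .
\]
A homomorphism $\rho$ from $\Gamma$ to a finite group is congruence if and only if its continuous extension $\wh\rho$ to $\wh\Gamma$ kills $C$. We will use two known results.

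\begin{theorem}\label{csp}
Let $H$ be either the unitary group of a hermitian $D$-space of dimension $\geq4$, or the special unitary group of a hermitian space of dimension $\geq4$ over a quadratic extension of $k$. Let $u$ be a finite place at which $H$ has rank $\geq2$, and let $K_H\subset H(\BA_f^u)$ be a compact open subgroup. Then $K_H$ is the profinite completion of $H(k)\cap K_H$.\qed
\end{theorem}

Indeed, the congruence kernel is central by work of Rapinchuk and Tomanov, cf.\ \cite{To} and \cite[\S9.5]{PlR}. The group $H(k)$ has no proper non-central normal subgroup \cite[Ch.~9]{PlR}. Hence the congruence kernel is dual to the metaplectic kernel, and this is trivial by \cite{PR1}; see \cite[Thms.~2 and 3]{PR2}.

\begin{theorem}[Moore \cite{Mo}]\label{moore}
A topological central extension of $\Sp_{2m}(\BQ_p)$ by a finite group splits if it splits over the subgroup $\SL_2(\BQ_p)$ attached to a long root.\qed
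\end{theorem}

\subsection{The subspaces $\Pi_i$}\label{ss:planes}
It is enough to prove Theorem \ref{main1} after shrinking $K$. So from now on $K$ is small, with respect to a maximal order $O_D$ and a lattice $\BL$. Then no non-trivial root of unity is a product of eigenvalues of an element of $K$ at a place above $3$.

Hermitian $D$-spaces are classified by their dimension at a finite place, and by their dimension and signatures over $k$. Fix an orthogonal decomposition $V=\Pi\oplus V_0$, with $\Pi$ indefinite of dimension two. Let $\Pi'$ be the totally positive space of dimension two, and fix an isometry $\Pi\otimes\BA_f\simeq\Pi'\otimes\BA_f$. Put $V'=\Pi'\oplus V_0$ and $G'=\U(V')$. We have thus identified $V\otimes\BA_f$ with $V'\otimes\BA_f$, and $G(\BA_f)$ with $G'(\BA_f)$. The set
\[
\Sigma=G'(k)\backslash G(\BA_f)/K
\]
is finite. Since $G(k)$ is dense in $G(\BA_f)$, we can choose representatives $g_1,\dots,g_r$ of $\Sigma$ in $G(k)$. We set
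\[
\Pi_i=g_i^{-1}\Pi .
\]

Until the end of Section \ref{s:proof1}, we assume $m\geq6$ and fix a homomorphism
\[
\rho\colon\Gamma\to Q
\]
to a finite group which is congruence on each $\Gamma_{\Pi_i}$. We have to show that $\rho$ is congruence. By assumption, there are compact open subgroups $K_i\subset\U(\Pi)(\BA_f)\cap g_iKg_i^{-1}$ such that
\begin{equation}\label{hyp}
\rho(g_i^{-1}\gamma g_i)=1\quad\text{for all }\gamma\in\U(\Pi)(k)\cap K_i .
\end{equation}

\section{Shimura varieties}\label{s:shimura}

\subsection{Auxiliary data}
We choose a prime $p>3$ which splits completely in $k$ and is so large that the following conditions hold.
\begin{itemize}
\item $p$ does not divide $|Q|$, and $D$ is split at the places above $p$.
\item $\BL_p$ is self-dual, $K=K_pK^p$ with $K_p=\Aut(\BL_p)$, and $g_i\in K_p$ for all $i$.
\item $\BL_p\cap\Pi_p$ is self-dual, and $K_i=\Aut(\BL_p\cap\Pi_p)K_i^p$ for all $i$.
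\end{itemize}
Fix an isomorphism $\BC\simeq\ov\BQ_p$. Let $R$ be the valuation ring of $\ov\BQ_p$, with residue field $\kappa$. The embedding $\tau_0$ now determines a place $v_0$ of $k$ above $p$.

Let $F$ be a CM quadratic extension of $k$ which is ramified at $v_0$, split at the other places above $p$, and non-split wherever $D$ is ramified. We embed $F$ into $D$. After conjugating the embedding, we may assume that $\CO_F=O_F\otimes\BZ_{(p)}$ lies in $\CO_D=O_D\otimes\BZ_{(p)}$. Let $\pi$ be a uniformizer of $F_{v_0}$ with $\bar\pi=-\pi$.

By an \emph{$F$-lattice}, resp.\ a \emph{$D$-lattice}, we mean a free module of finite rank over $\CO_F$, resp.\ $\CO_D$, with a perfect hermitian form. These rings are semi-local, and every lattice has an orthogonal basis. An $F$-lattice $W$ gives a $D$-lattice $W_D=W\otimes_{\CO_F}\CO_D$. An \emph{$F$-sublattice} of a $D$-lattice $\Lambda$ is an $\CO_F$-submodule $W$ which is an $F$-lattice for the restricted form. In this case $\Lambda=W_D\oplus W^\perp$. We have the $D$-lattices
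\[
L=V\cap\BL_p=L_\Pi\oplus N_0,\qquad L'=V'\cap\BL_p=L_{\Pi'}\oplus N_0 ,
\]
whose summands span $\Pi$, $\Pi'$ and $V_0$.

Let $\CX$ be the space of negative quaternionic lines in $V\otimes_{\tau_0}\BR$, and let
\[
M=\Gamma\backslash\CX=\Aut(L)\backslash\bigl(\CX\times G(\BA_f^p)/K^p\bigr).
\]
We denote by $T$ the $Q$-torsor on $M$ defined by $\rho$.

A $D$-lattice is determined by its rank and signatures. This follows from weak approximation and the uniqueness of self-dual lattices at $p$. Hence $M$ classifies triples $(\Lambda,\ell,\eta K^p)$, where $\Lambda$ is a $D$-lattice with the rank and signatures of $V$, where $\ell$ is a negative line at $\tau_0$, and where $\eta\colon V^p\to\Lambda^p$ is an isometry. Similarly, $\Sigma$ classifies pairs $c=(\Lambda,\eta K^p)$ with $\Lambda$ totally positive of rank $m$. We call these \emph{definite pairs}. Each of them is isomorphic to one of the pairs $c_i=(L',g_iK^p)$.

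\subsection{The moduli problem}
Let $\Phi$ be a CM type of $F$, let $\varphi_0\in\Phi$ be the embedding above $\tau_0$, and put $\varpi=\varphi_0(\pi)\in R$. Fix an abelian scheme $A_0$ over $R$ with complex multiplication by $O_F$ of type $\Phi$, together with a compatible polarization of degree prime to $p$.

Let $2\leq d\leq m$, and let $N$ be a totally positive $D$-lattice of rank $m-d$. We denote by $\CS_{d,N}$ the moduli space over $R$ of the following data $(A,\iota,\lambda,\bar\eta)$.
\begin{itemize}
\item $A$ is an abelian scheme up to prime-to-$p$ isogeny, $\iota$ is an action of $\CO_F$, and $\lambda$ is a prime-to-$p$ polarization whose Rosati involution induces complex conjugation on $\CO_F$.
\item $\Lie A$ satisfies the Kottwitz condition with multiplicities $(d-1,1)$ at $(\varphi_0,\bar\varphi_0)$, and $(d,0)$ at $(\varphi,\bar\varphi)$ for the other $\varphi\in\Phi$. On its $v_0$-component $\Lie_0A$ we have $\wedge^2(\iota(\pi)-\varpi)=0$.
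\item $\bar\eta$ is a $K^p$-orbit of isometries
\[
\eta\colon V^p\xrightarrow{\ \sim\ }W^p(A)_D\oplus N^p .
\]
Here $W^p(A)$ is the module of $F$-linear maps from the rational prime-to-$p$ Tate module of $A_0$ to that of $A$, with the hermitian form defined by the two polarizations.
\end{itemize}
Isomorphisms are required to preserve $\lambda$. A $\kappa$-point of $\CS_{d,N}$ is called a \emph{worst point} if $\iota(\pi)$ kills $\Lie_0A$.

\begin{proposition}\label{model}
The functor $\CS_{d,N}$ is a disjoint union of flat projective $R$-schemes of relative dimension $d-1$, on which $\omega=\det(\Lie A)^{-1}$ is ample. It is smooth outside the worst points, which are isolated. Shrinking $K^p$ gives finite \'etale covers.
\end{proposition}

\begin{proof}
At any point, $W^p(A)$ is isometric to $W^p$ for a unique hermitian $F$-space $W$ of signature $(d-1,1)$ at $\tau_0$ and $(d,0)$ elsewhere; the invariant of $W$ at $v_0$ is dictated by the product formula. Fixing $W$ and the double coset $\U(W)(\BA_f^p)\,\eta K^p$ defines an open and closed subfunctor. This subfunctor is the fiber over $A_0$ of the integral model of \cite[\S\S4, 5]{RSZ2} for $W$, with self-dual level at $p$ and with level $\U(W)(\BA_f^p)\cap\eta K^p\eta^{-1}$ away from $p$. It is a scheme because $K$ is small. It is finite over a Siegel moduli space, so $\omega$ is ample. Flatness and the statement on the smooth locus are \cite[Thm.~4.5]{Pa}, cf.\ \cite[Prop.~2.1]{RTW}.

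For properness, consider a semi-abelian degeneration. If its toric part were non-zero, the Lie algebra would have a non-zero component at every place of $F$ above $p$. Since $k\neq\BQ$, the Kottwitz condition forces one of these components to vanish.
\end{proof}

Let $W_1\subset N$ be an $F$-sublattice of rank $e>0$, with orthogonal complement $N'$. The Serre tensor construction gives a \emph{transition map}
\[
\CS_{d,N}\to\CS_{d+e,N'},\qquad A\mapsto A\times(W_1\otimes_{\CO_F}A_0).
\]

\subsection{The complex fiber}\label{ss:complex}
For a complex point of $\CS_{d,N}$, the module
\[
W(A)=\Hom_{\CO_F}\bigl(H_1(A_0,\BZ_{(p)}),H_1(A,\BZ_{(p)})\bigr)
\]
is an $F$-lattice, and the Hodge structure determines a negative complex line in it at $\tau_0$. Let $\ell$ be the quaternionic line which this line spans. The triple $(W(A)_D\oplus N,\ell,\bar\eta)$ is a point of $M$. We obtain continuous maps
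\[
\CS_{d,N}(\BC)\to M
\]
which commute with the transition maps. By the Riemann existence theorem, $T$ pulls back to an \'etale $Q$-torsor on the generic fiber of each $\CS_{d,N}$, compatibly with the transition maps. We denote all these torsors by $T$.

Let $W\subset L$ be an $F$-sublattice of rank $d$ which is indefinite at $\tau_0$. Put $\Gamma_W=\Gamma\cap\U(W)$. The determinant of an element of $\Gamma_W$ is a root of unity, so $\Gamma_W\subset\SU(W)$. By complex uniformization \cite[\S3]{RSZ2}, the quotient by $\Gamma_W$ of the ball of negative lines of $W$ is a connected component of $\CS_{d,W^\perp}(\BC)$. On this component, $T$ has monodromy $\rho|_{\Gamma_W}$.

\subsection{The worst points}
Let $c=(\Lambda,\eta K^p)$ be a definite pair, and let $W\subset\Lambda$ be an $F$-sublattice of rank $d\geq2$. The embeddings $\varphi_0$ and $\bar\varphi_0$ induce the same map $O_F\to\kappa$. Therefore $W\otimes A_{0,\kappa}$, with the level structure $\eta$, is a worst point
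\[
x(c,W)\in\CS_{d,W^\perp}(\kappa).
\]
For $W\subsetneq W'$, the transition map takes $x(c,W)$ to $x(c,W')$.

\begin{lemma}\label{worst}
Every worst point is of the form $x(c,W)$.
\end{lemma}

\begin{proof}
At a worst point, Verschiebung and $\pi$ have the same image on the Dieudonn\'e module of $A[v_0^\infty]$. Hence $A[v_0^\infty]\simeq A_0[v_0^\infty]^d$, equivariantly for $O_F$. At every other place of $F$ above $p$, the $p$-divisible groups of $A$ and $A_0$ are both \'etale or both multiplicative. So $A[p^\infty]\simeq A_0[p^\infty]^d$.

Over a large finite field, the Frobenius of $A_0$ is an element of $F$. Dividing the Frobenius of $A$ by it gives a semisimple element whose eigenvalues are algebraic units with all absolute values equal to one. Thus the two Frobenius elements agree after enlarging the field. By Tate's theorem, $W=\Hom_{\CO_F}(A_0,A)$ has rank $d$, and $W\otimes A_0\to A$ is a prime-to-$p$ isogeny. The polarizations make $W$ a totally positive $F$-lattice. We take $\Lambda=W_D\oplus N$.
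\end{proof}

\section{Local models}\label{s:local}

For an $R$-scheme and a geometric point $y$ of its special fiber, let $\Psi_y$ be the generic fiber of the strict localization at $y$. Since $|Q|$ is prime to $p$, the smooth base change theorem \cite[XVI, 1.2]{SGA4} shows that a smooth morphism taking $y'$ to $y$ induces bijections
\begin{equation}\label{sbc}
H^i(\Psi_y,Q)\xrightarrow{\ \sim\ }H^i(\Psi_{y'},Q),\qquad i=0,1 .
\end{equation}
In particular, at a point of smoothness $\Psi_y$ is connected and carries only trivial $Q$-torsors.

\begin{proposition}\label{milnor}
{\rm (i)} The scheme $\CS_{d,N}$ is normal. For $d\geq3$, so is its special fiber.

{\rm (ii)} Let $x$ be a worst point, and let $x'$ be its image under a transition map $\CS_{d,N}\to\CS_{d',N'}$. A $Q$-torsor on $\Psi_{x'}$ is trivial if and only if its pull-back to $\Psi_x$ is trivial.
\end{proposition}

\begin{proof}
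Trivializing the $v_0$-component of the de Rham homology, as a polarized $O_F$-module, gives the local model diagram
\[
\CS_{d,N}\longleftarrow\wt\CS_{d,N}\longrightarrow\mathbf M_d ,
\]
in which both arrows are smooth, cf.\ \cite[Ch.~3]{RZ}, \cite[Thm.~2.2]{Pa}. The worst points lie over one point of $\mathbf M_d$. Near this point, the Hodge filtration is the graph of the matrix $X$ by which $\pi$ acts on the Lie algebra. In terms of $Y=\varpi-X$, this chart of $\mathbf M_d$ is
\[
Z_d=\{Y\in\mathrm{Mat}_d\mid Y^t=Y,\ \wedge^2Y=0,\ \tr Y=2\varpi\},
\]
cf.\ \cite[\S4]{Pa}. Once the de Rham homology of $W_1\otimes A_0$ is trivialized, the transition map extends to a map of local model diagrams, which is given on the charts by $Y\mapsto\mathrm{diag}(Y,0)$. By \eqref{sbc}, it suffices to prove the assertions for $Z_d\subset Z_{d'}$ at the origin.

The symmetric matrices of rank $\leq1$ form the Veronese cone. Writing $Y=zz^t$, we get
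\[
Z_d=\wt Z_d/\{\pm1\},\qquad\wt Z_d=\{z_1^2+\dots+z_d^2=2\varpi\}.
\]
The hypersurface $\wt Z_d$ has smooth generic fiber. Its special fiber is reduced for $d\geq2$ and normal for $d\geq3$. As $p$ is odd, this proves (i).

Let $\Psi_d$ and $\wt\Psi_d$ be the schemes $\Psi_y$ at the origins of $Z_d$ and $\wt Z_d$. Then $\wt\Psi_d\to\Psi_d$ is a $\{\pm1\}$-torsor. It is connected, because $\wt Z_d$ is normal, and it is the restriction of $\wt\Psi_{d'}\to\Psi_{d'}$.

We claim that every $Q$-torsor on $\wt\Psi_{d'}$ is trivial. Since $\wt Z_{d'}$ is smooth outside the origin, the torsor extends to the punctured strict localization, by \eqref{sbc}. The situation descends to a strictly henselian discrete valuation ring inside $R$. There the local ring is a complete intersection of dimension $d'\geq3$, so its punctured spectrum is simply connected by the purity theorem \cite[X, 3.4]{SGA2}. This proves the claim.

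Consequently a $Q$-torsor on $\Psi_{d'}$ is induced by a homomorphism $\{\pm1\}\to Q$. Its restriction to $\Psi_d$ is induced by the same homomorphism from the connected torsor $\wt\Psi_d$. This proves (ii).
\end{proof}

\section{The basic locus}\label{s:basic}

\subsection{Statement of the result}
In this section $d=5$. Let $\CS$ be a connected component of $\CS_{5,N}$. Its special fiber $X$ is normal and projective of dimension four. The \emph{basic locus} $X^b\subset X$ is the reduced closed subscheme where $A[v_0^\infty]$ is supersingular.

\begin{proposition}\label{integralcsp}
Let $\CT$ be an \'etale $Q$-torsor on $\CS$. There is an open normal subgroup $K'^p\subset K^p$ such that $\CT$ becomes trivial on the inverse image of $\CS$ at level $K'^p$.
\end{proposition}

\subsection{Hasse invariants}\label{ss:hasse}

\begin{lemma}\label{hasse}
There are three sections of a very ample power of $\omega$ on $X$ whose common zero locus is contained in $X^b$.
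\end{lemma}

\begin{proof}
Let $X^\circ$ be the complement of the worst points. Let $\CH$ be the $v_0$-component of the de Rham homology over $X^\circ$, and let $\CF\subset\CH$ be the Hodge filtration, so that $\CH/\CF=\Lie_0A$. The bundle $\ov\CH=\CH/\pi\CH$ has rank five and carries the perfect symmetric form $\langle x,\pi y\rangle$. On $X^\circ$, the element $\pi$ acts on $\Lie_0A$ with rank one. Hence the image $\CL$ of $\CF$ in $\ov\CH$ is a line subbundle. Both $\CF$ and $\pi\CH$ are Lagrangian, so $\CF\cap\pi\CH=\pi\CL^\perp$. It follows that
\[
\det(\Lie_0A)^{-1}\simeq\det\CF\simeq\CL\otimes\det\CL^\perp\simeq\CL^2\otimes\det\ov\CH .
\]
The bundle $\det\ov\CH$ has order at most two. The other components of $\Lie A$ belong to multiplicative $p$-divisible groups, so their determinants have finite order. Thus $\CL^2$ and $\omega$ agree on $X^\circ$ up to torsion.

Let $\BD_x$ be the covariant Dieudonn\'e module of $A[v_0^\infty]$ at $x\in X(\kappa)$, with Verschiebung $\bV$. For $j\geq1$, put
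\[
X_j=\{x\in X(\kappa)\mid\bV^i\BD_x\subset\pi^{i-1}\BD_x\text{ for }1\leq i\leq j\}.
\]
Then $X_1=X(\kappa)$. Let $Z$ be a reduced closed subscheme of $X$ which lies in $X^\circ$ and satisfies $Z(\kappa)\subset X_j$. Over the perfection of $Z$, the Dieudonn\'e crystal gives a $\pi$-torsion free module $\BD$ over the sheaf of Witt vectors, with $\BD/\pi\BD=\ov\CH$. An endomorphism of $\BD$ which is divisible by $\pi$ at all closed points is divisible by $\pi$. Hence $\bV_j=\pi^{1-j}\bV^j$ acts on $\BD$.

Modulo $\pi$, the operator $\bV$ has image $\CL$, and $\bV_j$ commutes with $\bV$. So $\bV_j$ induces a $p^{-j}$-linear endomorphism of $\CL$, that is, a section of $\CL^{p^j-1}$. This section vanishes at $x$ if and only if $\bV_j\bV\BD_x\subset\pi\BD_x$, which means $x\in X_{j+1}$. A suitable power of it is a section of a positive power of $\omega$ on $Z$ itself, and a further power extends to $X$.

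Now choose a section $s_0$ of a positive power of $\omega$ which vanishes at no worst point. Applying the construction twice, we obtain sections $s_1$ and $s_2$ such that the common zeros of $s_0,s_1,s_2$ lie in $X_3$. After taking powers, all three are sections of the same very ample bundle.

It remains to see that $X_3\subset X^b$. Consider the slopes of $\pi^{-1}\bV$ on $\BD_x[1/p]$, normalized so that $\pi$ has valuation one. This space has dimension five over the completed maximal unramified extension of $F_{v_0}$. By the polarization, the slopes are symmetric about zero. If they are not all zero, the negative part has dimension at most two and integral total slope, so some slope is $\leq-1/2$. But for $x\in X_3$ all slopes are $\geq-1/3$.
\end{proof}

\begin{lemma}\label{lefschetz}
An \'etale $Q$-torsor on $\CS$ which is trivial on $X^b$ is trivial.
\end{lemma}

\begin{proof}
Let $Y$ be a connected component of the restriction of the torsor to $X$. It is normal, hence irreducible, of dimension four. Let $Z\subset X^b$ be the zero locus in Lemma \ref{hasse}. Its inverse image in $Y$ is the preimage of a linear subspace of codimension at most three under a finite map from $Y$ to a projective space. It is therefore non-empty and connected \cite[Thm.~7.1]{Jo}. Since the torsor is trivial on $Z$, the component $Y$ has degree one over its image. So the torsor is trivial on $X$. As $\CS$ is proper and $R$ is henselian, it is trivial on $\CS$.
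\end{proof}

\subsection{Uniformization}
Let $\CN$ be the reduced scheme underlying the height zero component of the Rapoport--Zink space for $F_{v_0}/\BQ_p$, with signature $(4,1)$ and self-dual level. By \cite[Thm.~1.1 and \S5]{RTW}, it has a locally finite stratification with the following properties.
\begin{itemize}
\item The closures $\CN_s$ of the strata are unions of strata. They form a partially ordered set whose order complex is the Bruhat--Tits building of the ramified group $\SU_5$.
\item Each $\CN_s$ is a point, a projective line, or a copy of the normal surface
\[
S=\{E\subset\kappa^4\text{ Lagrangian}\mid E\cap\sigma E\neq0\}.
\]
Here $\sigma$ is the Frobenius of a symplectic space $\BF_p^4$.
\end{itemize}

\begin{lemma}\label{RZsc}
The scheme $\CN$ is connected, and every \'etale $Q$-torsor on it is trivial.
\end{lemma}

\begin{proof}
We first treat $S$. The surface $S'=\{x\in\BP^3\mid\langle x,\sigma x\rangle=0\}$ is smooth, hence simply connected. It stays so when its finitely many $\BF_p$-points are removed. On their complement, $x\mapsto x+\sigma x$ defines a map to $S$. This map is generically bijective, since a general $E\in S$ determines $x$ through $\sigma x=E\cap\sigma E$. A connected \'etale cover of the normal surface $S$ is irreducible, so its pull-back is connected. Hence $S$ is simply connected.

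Now let $\CT$ be a torsor on $\CN$. It is trivial on every $\CN_s$, and its sets of sections over the $\CN_s$ form a local system on the building. The building is contractible, so there is a compatible family of sections. The union of their images is closed in $\CT$ and maps bijectively to $\CN$. Its translates under $Q$ partition $\CT$. It is therefore also open, and it defines a section.
\end{proof}

\begin{proof}[Proof of Proposition \ref{integralcsp}]
By the uniformization theorem \cite[Thm.~6.30]{RZ}, in the variant with an auxiliary CM abelian scheme used in \cite[\S8]{RSZ1}, we have a finite decomposition
\[
X^b=\coprod\nolimits_j\Theta_j\backslash\CN ,
\]
which is compatible with change of level. The groups $\Theta_j$ act freely and have the following form. There is a totally positive hermitian $F$-space $W'$ of dimension five, and $\Theta_j$ is the intersection of $\U(W')(k)$ with a compact open subgroup
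\[
\prod_{v\mid p,\ v\neq v_0}\GL_5(\BZ_p)\times\bigl(\U(W')(\BA_f^p)\cap\eta_jK^p\eta_j^{-1}\bigr)\subset\U(W')(\BA_f^{v_0}).
\]
The determinant of an element of $\Theta_j$ has norm one and is a unit away from $v_0$. It is also a unit at $v_0$, because $v_0$ does not split. So it is a root of unity, and $\Theta_j\subset\SU(W')$ since $K$ is small.

By Lemma \ref{RZsc}, the restriction of $\CT$ to $X^b$ is given by homomorphisms $\Theta_j\to Q$. The group $\SU(W')$ has rank two at $v_0$. By Theorem \ref{csp}, these homomorphisms extend continuously to
\[
\prod_{v\mid p,\ v\neq v_0}\SL_5(\BZ_p)\times\bigl(\SU(W')(\BA_f^p)\cap\eta_jK^p\eta_j^{-1}\bigr).
\]
They kill the factors $\SL_5(\BZ_p)$, which are generated by pro-$p$ subgroups. Hence there is an open normal subgroup $K'^p$ such that they kill $\Theta_j\cap\eta_jK'^p\eta_j^{-1}$ for all $j$. Then $\CT$ is trivial on the basic locus at level $K'^p$. We conclude by applying Lemma \ref{lefschetz} at this level.
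\end{proof}

\section{Good reduction of the cover}\label{s:good}

We say that $T$ is \emph{unramified} at a $\kappa$-point $x$ of $\CS_{d,N}$ if it is trivial on $\Psi_x$. This is automatic unless $x$ is a worst point.

\begin{proposition}\label{extend}
The torsor $T$ extends to an \'etale $Q$-torsor on every $\CS_{d,N}$.
\end{proposition}

\begin{lemma}\label{chain}
Let $c=(\Lambda,\eta K^p)$ be a definite pair. If $T$ is unramified at $x(c,W)$ for one $F$-sublattice $W\subset\Lambda$ of rank $\geq2$, then this is so for all of them.
\end{lemma}

\begin{proof}
By Proposition \ref{milnor}, the property does not change when $W$ is enlarged or shrunk. So it suffices to compare two $F$-sublattices $P$ and $P'$ of rank two. If they are orthogonal, both are contained in the $F$-sublattice $P\oplus P'$, and we are done.

In general, we look for $x,y\in\Lambda$ such that three Gram matrices are invertible: that of $x,y$, that of $x,y$ together with a basis of $P$, and that of $x,y$ together with a basis of $P'$. This is a condition modulo each $v\mid p$. By Morita equivalence, $\Lambda/v$ corresponds to a symplectic $\BF_p$-space of dimension $2m$, and $x,y$ correspond to four vectors in it. The condition is the non-vanishing of three Pfaffians. Each is a non-zero polynomial of degree at most one in every coordinate. Since $p>3$, their product does not vanish at all $\BF_p$-points. Hence $x$ and $y$ exist.

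An orthogonal basis of $x\CO_D+y\CO_D$ spans an $F$-sublattice $P''$. The orthogonal complement of $P_D+P''_D$ is a $D$-lattice of rank $m-4\geq2$. It therefore contains an $F$-sublattice of rank two, which is orthogonal to both $P$ and $P''$. The same holds for $P'$ and $P''$. So the general case follows from the orthogonal one.
\end{proof}

\begin{lemma}\label{seed}
For each $i$, there is an $F$-sublattice $P\subset L'$ of rank two such that $T$ is unramified at $x(c_i,P)$.
\end{lemma}

\begin{proof}
Let $P$ be spanned by an orthogonal basis of $L_{\Pi'}$, so that $P^\perp=N_0$. Define $\CS_i$ in the same way as $\CS_{2,N_0}$, but with a $K_i^p$-orbit of isometries $\eta'\colon\Pi^p\to W^p(A)_D$ as level structure. Setting $\eta=(\eta'\oplus\mathrm{id})\circ g_i$ gives an \'etale map
\[
\CS_i\to\CS_{2,N_0}.
\]
Its image contains $x(c_i,P)$, since we may take for $\eta'$ the fixed isometry $\Pi^p\simeq\Pi'^p$.

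The map $\CS_i(\BC)\to M$ factors through the manifold $M_i$ which is attached to $(\Pi,K_i)$ as $M$ is to $(V,K)$. By strong approximation, $M_i$ is connected, with fundamental group $\U(\Pi)(k)\cap K_i$. The map $M_i\to M$ induces $\gamma\mapsto g_i^{-1}\gamma g_i$ on fundamental groups. By \eqref{hyp}, the torsor $T$ is trivial on $M_i$, and hence on the generic fiber of $\CS_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extend}]
Every definite pair is isomorphic to some $c_i$. By Lemmas \ref{worst}, \ref{chain} and \ref{seed}, the torsor $T$ is unramified at all $\kappa$-points. Let $j$ be the inclusion of the generic fiber. We have $j_*Q=Q$ by normality. The sheaf $j_*T$ has a section on an \'etale neighborhood of each $\kappa$-point, and by properness these neighborhoods cover $\CS_{d,N}$. Hence $j_*T$ is a $Q$-torsor.
\end{proof}

\begin{proposition}\label{unitary}
Let $W\subset L$ be an indefinite $F$-sublattice of rank five. Then $\rho|_{\Gamma_W}$ extends to a homomorphism
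\[
\rho_W\colon\SU(W)(\BA_f^p)\cap K^p\to Q .
\]
\end{proposition}

\begin{proof}
Apply Propositions \ref{extend} and \ref{integralcsp} to the component described in \S\ref{ss:complex}. We find that $\rho$ kills $\Gamma_W\cap K'^p$ for some open normal subgroup $K'^p\subset K^p$. By strong approximation, $\Gamma_W$ is dense in $\SU(W)(\BA_f^p)\cap K^p$, and the assertion follows.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s:proof1}

Fix a place $w\neq v_0$ of $k$ above $p$, and put $\Gamma^*=G(k)\cap K^w$. We have $G(k_w)\simeq\Sp_{2m}(\BQ_p)$ and $K_w\simeq\Sp_{2m}(\BZ_p)$. We first prove that $\rho$ is invariant under one Hecke translate.

\begin{proposition}\label{hecke}
There is an element $t\in\Gamma^*\smallsetminus\Gamma$ such that $\rho(t^{-1}\gamma t)=\rho(\gamma)$ for all $\gamma$ in a congruence subgroup of $\Gamma\cap t\Gamma t^{-1}$.
\end{proposition}

\subsection{Chains of planes}
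Write $D=F\oplus\mathbf jF$ with $\mathbf ja=\bar a\mathbf j$ for $a\in F$, and decompose $h=h_F+\mathbf j\psi$. Then $\psi$ is a symplectic form on the $F$-space $V$, and $h_F$ is a hermitian form of signature $(2m-2,2)$ at $\tau_0$. The $\psi$-orthogonal of an $F$-subspace $Y$ is the $h_F$-orthogonal of $Y\mathbf j$, and $Y\mathbf j$ has the same signature as $Y$.

In this section, a \emph{plane} is a two-dimensional $F$-subspace which is isotropic for $\psi$ and non-degenerate for $h_F$. The planes form a $k$-variety $\CP$ which is homogeneous under $G$. It is open in the Weil restriction of an isotropic Grassmannian, so it satisfies weak approximation. A $\psi$-isotropic subspace $Y$ is called \emph{admissible} if $Y\cap L$ is an $F$-lattice. We use the same word over $k_p=k\otimes\BQ_p$. Among isotropic subspaces, admissibility is a $p$-adically open condition.

Two indefinite planes $P,P'\in\CP(k_{\tau_0})$ are called \emph{adjacent} if $P\cap P'=0$ and $h_F$ has signature $(3,1)$ on $P+P'$.

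\begin{lemma}\label{realchain}
Any two indefinite planes in $\CP(k_{\tau_0})$ are joined by a chain of adjacencies of odd length.
\end{lemma}

\begin{proof}
The connected group $\Sp(n,1)$ acts transitively on the indefinite planes and preserves adjacency, which is an open and symmetric relation. Inside a $\psi$-isotropic subspace of signature $(3,1)$, we find three pairwise adjacent planes. So the classes of the equivalence relation generated by adjacency are open, and there is only one class. The triangle allows us to change the parity of a chain.
\end{proof}

Fix an admissible indefinite plane $P_0\in\CP(k)$, for example the span of an orthogonal basis of $L_\Pi$.

\begin{lemma}\label{bridge}
Let $\CU$ be an open neighborhood of $P_0$ in $\CP(k_p)$. There are non-empty open subsets $\CU_0,\CU_1\subset\CU$, with $P_0\in\CU_0$, which have the following property. Let $P,P'\in\CP(k)$ be adjacent, with $P\in\CU_0$ and $P'\in\CU_1$. Then there is an indefinite plane $P''\in\CP(k)\cap\CU$ such that $P+P''$ and $P'+P''$ are admissible of dimension four.
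\end{lemma}

\begin{proof}
Let $e_1,e_2$ be an orthogonal basis of $P_0\cap L$. As $m\geq6$, there are orthonormal vectors $e_3,\dots,e_6\in\BL_p$ which are orthogonal to $e_1,e_2$. For a high power $\epsilon$ of $p$, the planes
\[
P^\flat=\langle e_1+\epsilon e_3,\ e_2+\epsilon e_4\rangle,\qquad P^\sharp=\langle e_1+\epsilon e_5,\ e_2+\epsilon e_6\rangle
\]
lie in $\CU$. The space $P_0+P^\sharp$ has the basis $e_1,e_2,e_5,e_6$. The space $P^\flat+P^\sharp$ has the basis $e_1+\epsilon e_3$, $e_2+\epsilon e_4$, $e_3-e_5$, $e_4-e_6$. Both Gram matrices are invertible modulo $p$, so both spaces are admissible.

For planes with $P\cap P'=0$, let $E$ be the $\psi$-orthogonal of $P+P'$, and put
\[
Y(P,P')=\{(x,y)\in E\times E\mid x\notin P+P',\ \psi(x,y)=0\}.
\]
This is a vector bundle over an open subset of an affine space, so it satisfies weak approximation. These varieties form a smooth family over the space of pairs $(P,P')$.

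The given basis of $P^\sharp$ is a $k_p$-point of $Y(P_0,P^\flat)$. By smoothness, there are neighborhoods $\CU_0$ of $P_0$ and $\CU_1$ of $P^\flat$ such that, for all $(P,P')\in\CU_0\times\CU_1$, some $k_p$-point of $Y(P,P')$ spans a plane with the required $p$-adic properties. These properties are open on $Y(P,P')$.

If $P$ and $P'$ are adjacent, then $E$ has signature $(2m-5,1)$ at $\tau_0$. There we choose a negative vector $x\in E$ outside $P+P'$, and a non-zero $y\in E$ orthogonal to $x$ for both $h_F$ and $\psi$. They span an indefinite plane. Weak approximation on $Y(P,P')$ now yields $P''$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{hecke}]
Put $e=|Q|$. For an indefinite plane $P\in\CP(k)$, the group $\Gamma_P^*=\Gamma^*\cap\SU(P)$ is dense in $\SU(P)(k_w)\simeq\SL_2(\BQ_p)$, by strong approximation. Choose $t_0\in\Gamma^*_{P_0}$ with an eigenvalue of non-zero valuation at $w$, and put $t=t_0^e$. Then $t\notin\Gamma$.

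Let $B\subset K_p$ be an open subgroup such that the $w$-component of $btb^{-1}$ lies in $tK_w$ for all $b\in B$. The orbit $\CU=B\cdot P_0$ is open in $\CP(k_p)$. For an indefinite plane $P\in\CP(k)\cap\CU$, define
\[
Y_P=\{a^e\mid a\in\Gamma^*_P\}\cap t\Gamma .
\]
The set of $a\in\SU(P)(k_w)$ with $a^e\in tK_w$ is open, and it contains a conjugate of $t_0$ under $B$. By density, $Y_P$ is non-empty.

Suppose that $P$ and $P''$ are two such planes and that $P+P''$ is admissible of dimension four. We claim that
\begin{equation}\label{step}
\rho(a^{-1}b)=1\quad\text{for all }a\in Y_P,\ b\in Y_{P''} .
\end{equation}
Indeed, $(P+P'')\cap L$ is contained in an indefinite $F$-sublattice $W$ of rank five. The homomorphism $\rho_W$ of Proposition \ref{unitary} is defined on $\Gamma_P^*$ and on $\Gamma^*_{P''}$, and it kills $e$-th powers. Since $a^{-1}b\in\Gamma_W$, we obtain \eqref{step}.

Let $\CU_0$ and $\CU_1$ be as in Lemma \ref{bridge}. The set $\Omega=\{b\in B\mid bP_0\in\CU_1\}$ is open and non-empty. Let $\gamma\in\Gamma\cap\Omega$. By Lemma \ref{realchain} and weak approximation, there is a chain of adjacent rational planes
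\[
P_0,P_1,\dots,P_l=\gamma P_0 ,
\]
with $l$ odd, whose members lie alternately in $\CU_0$ and $\CU_1$. Between consecutive members we insert the plane given by Lemma \ref{bridge}. For each plane $P$ of the resulting chain we choose an element of $Y_P$, beginning with $t$ and ending with $\gamma t\gamma^{-1}$. Multiplying the relations \eqref{step}, we get
\[
\rho(t^{-1}\gamma t\gamma^{-1})=1 .
\]
Thus the homomorphisms $\rho$ and $\gamma\mapsto\rho(t^{-1}\gamma t)$ on $\Gamma\cap B$ agree on $\Gamma\cap\Omega$. Since $\Gamma$ is dense in $K_p$, this set contains a coset of a congruence subgroup. They therefore agree on that subgroup.
\end{proof}

\subsection{End of the proof}
Put $C_1=C\cap\ker\wh\rho$ and $\ov C=C/C_1$. The group $\ov C$ is finite, and we have to show that it is trivial.

By Proposition \ref{hecke}, the subgroup $C_1$ is normalized by $t$, as well as by $\Gamma$. The group $K_w$ is a maximal compact subgroup of $G(k_w)$, and every proper open subgroup of $G(k_w)$ is compact \cite{Pr}. So $\Gamma$ and $t$ generate a dense subgroup of $G(k_w)$. This subgroup contains $\Gamma=\Gamma^*\cap K_w$, and therefore equals $\Gamma^*$. Let $\CG$ be the quotient by $C_1$ of the closure of $\Gamma^*$ in $\wh G$. We obtain an exact sequence
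\[
1\to\ov C\to\CG\to G(k_w)\times K^w\to1 .
\]
The group $\Gamma^*$ is dense in $\CG$. Hence Theorem \ref{csp} has the following consequence.
\begin{equation}\label{factor}
\text{Every continuous map from $\CG$ to a profinite group factors through $K^w$.}
\end{equation}
Here maps are understood to be homomorphisms. We apply this first to $\CG\to\Aut(\ov C)$. It shows that the inverse image $\CG_w$ of $G(k_w)$ is a central extension of $G(k_w)$ by $\ov C$.

Put $H=\U(\Pi_1)$, and let $\CH$ be the closure of $\Gamma^*\cap H$ in $\CG$. By strong approximation, $\CH$ maps onto $H(k_w)\times(K^w\cap H(\BA_f^w))$. The kernel $\CH\cap\ov C$ lies in the open subgroup $\wh\Gamma/C_1$, hence in the closure of $\Gamma_{\Pi_1}$. Since $\rho$ is congruence on $\Gamma_{\Pi_1}$, this kernel is killed by $\wh\rho$. But $\wh\rho$ is injective on $\ov C$, so $\CH\cap\ov C=1$.

It follows that $\CG_w$ splits over $H(k_w)\simeq\Sp_4(\BQ_p)$, which contains the group $\SL_2(\BQ_p)$ of a long root. By Theorem \ref{moore}, the extension $\CG_w$ splits. The splitting is unique, because $G(k_w)$ is perfect. Its image is therefore a closed normal subgroup of $\CG$. The quotient of $\CG$ by this subgroup is an extension of $K^w$ by $\ov C$, and so it is profinite. Now \eqref{factor} gives $\ov C=1$. Hence $\rho$ is congruence. The other implication in Theorem \ref{main1} is obvious.\qed

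\section{Proof of Theorem \ref{main2}}\label{s:proof2}

(i) A homomorphism from $\Gamma$ to a finite group which kills the $\Delta_i$ is congruence on each $\Gamma_{\Pi_i}$. By Theorem \ref{main1}, it extends continuously to $K$. Hence the profinite completion of $\ov\Gamma$ is $K/J$.

By strong approximation, the closure of $\Delta_1$ is open in $\U(\Pi_1)(\BA_f)$. For every finite place $v$, the Lie algebra of $J\cap G(k_v)$ is therefore a non-zero ideal in the simple Lie algebra of $G(k_v)$. So $J\cap G(k_v)$ is open. For almost all $v$, it contains $\Sp_4(O_{k_v})$ and is normalized by $\Sp_{2m}(O_{k_v})$. Since the latter group is generated by transvections, it is then contained in $J$. Thus $J$ is open in $K$, and $K/J$ is finite.

(ii) As $K$ is small, $\Gamma$ is torsion free. The group $\Gamma_{\Pi_i}$ acts cocompactly on a totally geodesic subspace of $\CX$, so it is quasiconvex in $\Gamma$.

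We claim that the family $(\Gamma_{\Pi_i})$ is malnormal. A non-trivial element of $\Gamma_{\Pi_i}$ is loxodromic, and its two fixed isotropic lines span $\Pi_i$ at $\tau_0$. If $g\Gamma_{\Pi_i}g^{-1}\cap\Gamma_{\Pi_j}\neq1$ with $g\in\Gamma$, it follows that $g\Pi_i=\Pi_j$, and hence $i=j$. Then $g$ acts with finite order on the totally positive space $\Pi_i^\perp$. Since $K$ is small, this action is trivial, and $g\in\Gamma_{\Pi_i}$. This proves the claim.

By \cite[Thm.~7.11]{Bo}, the group $\Gamma$ is hyperbolic relative to the $\Gamma_{\Pi_i}$. The Dehn filling theorem now provides a finite subset of $\Gamma\smallsetminus\{1\}$ such that the following hold whenever the $\Delta_i$ avoid it. First, $\ov\Gamma$ is hyperbolic relative to the finite groups $\Gamma_{\Pi_i}/\Delta_i$, and hence is hyperbolic \cite[Thm.~1.1, Cor.~1.2]{Os}. Second, the kernel of $\Gamma\to\ov\Gamma$ is a free product of conjugates of the $\Delta_i$ \cite[Thm.~7.19]{DGO}. This kernel has cohomological dimension four, whereas a subgroup of finite index of $\Gamma$ has cohomological dimension $4n$. So $\ov\Gamma$ is infinite.\qed

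\end{document}
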